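# The three-dimensional Brezis–Nirenberg problem at and beyond the first eigenvalue

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every smooth bounded domain of $\mathbb R^3$, the Dirichlet problem $-\Delta u=\lambda u+u^5$ has a sign-changing solution for all $\lambda\in[\lambda_1,\lambda_3)$, in particular at $\lambda=\lambda_1$. For $\lambda$ slightly below $\lambda_1$ it has a least-energy sign-changing solution. The pure Neumann problem $-\Delta u=u^5$ also has a nontrivial solution in every such domain. The proofs combine a min-max for a nonlinear Neumann-type eigenvalue with a sharp conformally invariant inequality, which we derive from the planar Blaschke–Santaló inequality.

## 1. Introduction

Let $\Omega\subset\mathbb R^3$ be a smooth bounded connected open set. Let $\lambda_1<\lambda_2\le\lambda_3\le\cdots$ be its Dirichlet eigenvalues, counted with multiplicity, and let $S=3(\pi/2)^{4/3}$ be the Sobolev constant. We study

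$$-\Delta u=\lambda u+u^5\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega,\tag{D}$$

$$-\Delta u=u^5\ \text{ in }\Omega,\qquad \partial_\nu u=0\ \text{ on }\partial\Omega.\tag{N}$$

Solutions are weak solutions; they are classical by standard regularity theory. We call $\int u^6$ the *energy* of a solution; this is three times the usual action. We write $u^\pm=\max(\pm u,0)$.

### Previous results

In dimensions $N\ge4$, the analogue of (D) has a nontrivial solution for every $\lambda>0$. This goes back to Brezis–Nirenberg [BN] and Capozzi–Fortunato–Palmieri [CFP]. The eigenvalues in dimension four are treated by Clapp–Weth [CW] and He–Liu–Wei–Wu [HLWW].

For a general domain in $\mathbb R^3$, solutions were known in intervals to the *left* of the eigenvalues.

- Positive solutions exist for $\lambda\in(\lambda_*,\lambda_1)$, for some $\lambda_*\in(0,\lambda_1)$ [BN]. Druet [Dr] characterized $\lambda_*$ through the mass of the Green function.
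- Cerami–Fortunato–Struwe [CFS] found solutions for $\lambda\in(\lambda_k-S|\Omega|^{-2/3},\lambda_k)$.
- Cheikh Ali–Premoselli [CP2] found least-energy solutions when the mass is positive somewhere. This covers a left neighbourhood of each eigenvalue.

Symmetry gives more. See Comte [Co], and Sun–Wei–Yang [SWY], who found infinitely many solutions in the ball for every $\lambda>0$. The paper [LVWW] surveys the subject. None of these results gives a solution at $\lambda=\lambda_1$, or immediately above it, in an arbitrary domain.

For $0<\lambda<\lambda_1$, least-energy sign-changing solutions exist when $N\ge4$ [CSS, RW, TYZ]. Their existence for $N=3$ is recorded as open in [CP1].

For (N), Comte and Knaap treated symmetric domains [CK1] and general domains of dimension $N\ge4$ [CK2]. Pistoia–Schiera–Tavares [PST] extended the latter result to systems, and noted that their argument does not apply when $N=3$.

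### New results

**Theorem 1.** *For every $\lambda\in[\lambda_1,\lambda_3)$, problem (D) has a sign-changing solution of energy less than $2S^{3/2}$. More generally, this holds for all $\lambda\in[\lambda_j,\lambda_{j+1})$ whenever $\lambda_j$ has an eigenfunction with $j$ nodal domains.*

The nodal condition always holds for $j=1,2$, so the second assertion contains the first. Together with [BN], it shows that (D) has a nontrivial solution on the whole interval $(\lambda_*,\lambda_3)$.

**Theorem 2.** *There is $\delta=\delta(\Omega)>0$ such that, for every $\lambda\in(\lambda_1-\delta,\lambda_1)$, problem (D) has a sign-changing solution of least energy among all sign-changing solutions. Its energy is less than $2S^{3/2}$.*

**Theorem 3.** *Problem (N) has a sign-changing solution of energy less than $S^{3/2}$.*

No symmetry, convexity, genericity or mass condition is assumed. We do not settle existence for all $\lambda>0$, and we do not claim that the solutions in Theorems 1 and 3 have least energy.

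### Method

Saldaña, Schiera and Tavares [SST] study pure Neumann Lane–Emden problems through a nonlinear eigenvalue, constrained by $\int|u|^{p-1}u=0$. They apply Lusternik–Schnirelmann theory to its dual form. The constraint amounts to measuring $u$ modulo constants, as in [PW].

We carry this idea over to (D). If $\phi$ is the first eigenfunction, the substitution $u=\phi w$ turns (D) at $\lambda_1$ into the weighted Neumann-type equation $-\operatorname{div}(\phi^2\nabla w)=\phi^6w^5$. The corresponding eigenvalue quotient is

$$\int\phi^2|\nabla w|^2\Big/\min_{t\in\mathbb R}\Big(\int\phi^6(w-t)^6\Big)^{1/3}.$$

For a bubble of width $\varepsilon$, the minimization in $t$ costs order $\varepsilon^{3/5}$, which defeats the usual test-function argument. For two opposite bubbles this cost cancels, and the sign of a term of order $\varepsilon$ decides the matter. The main new fact is that **this sign is always favourable at a pair of points maximizing $\phi(x)\phi(y)|x-y|$.** We then count min-max levels below the two-bubble threshold, an idea of Devillanova–Solimini [DS] and Clapp–Weth [CW].

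## 2. A sharp conformal inequality

**Proposition 4.** *Let $\rho:\mathbb R^3\to[0,\infty)$ be continuous, with $\rho(0)=1$ and $|\zeta|^2\rho(\zeta)\to1$ at infinity. Suppose that*

$$\rho(\zeta)\rho(\zeta')|\zeta-\zeta'|^2\le1\qquad\text{for all }\zeta,\zeta'.\tag{2.1}$$

*Let $a(r)$ be the mean of $\rho$ over $\{|\zeta|=r\}$. Assume that $a>0$, that $a=1+O(r^2)$ as $r\to0$, and that $r^2a=1+O(r^{-2})$ as $r\to\infty$. Then*

$$2m:=\int_0^\infty\Big(\frac1{r^2a(r)}-\frac1{r^2}-1\Big)dr\ge0,\tag{2.2}$$

*with equality if and only if $\rho(\zeta)=(1+|\zeta|^2)^{-1}$.*

*Proof.* Taking $\zeta'=0$ and $\zeta'\to\infty$ in (2.1) gives $\rho\le\min(1,|\zeta|^{-2})$. Fix a unit vector $e$ and put $p(t)=\rho(te)$ for $t\in\mathbb R$. We prove two inequalities on this line. The first is

$$\int_{\mathbb R}p\le\pi.\tag{2.3}$$

Let $K\subset[-1,1]^2$ be the closed convex hull of the points $\pm\sqrt{p(t)}\,(1,t)$. It is centrally symmetric and contains $(1,0)$ and $(0,1)$. By (2.1) and bilinearity, $|\det(k,k')|\le1$ for all $k,k'\in K$. Thus the rotation of $K$ by a right angle lies in the polar body $K^\circ$.

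The Blaschke–Santaló inequality for symmetric planar convex bodies [Sc] states that $|K||K^\circ|\le\pi^2$. Hence $|K|\le\pi$. Since $K$ contains the set $\{(\xi,\xi t):\xi^2\le p(t)\}$, whose area is $\int p$, we obtain (2.3).

The second inequality is

$$\int_0^\infty\frac{1-p(t)}{t^2}\,dt+\int_0^\infty\big(1-t^2p(-t)\big)\,dt\ge\pi.\tag{2.4}$$

For $k>0$ put $f(k)=p(1/k)$ and $g(k)=k^2p(-k)$. These functions take values in $[0,1]$ and tend to $1$ at infinity. By (2.1),

$$f(k)g(l)\le\Big(\frac{kl}{1+kl}\Big)^2.$$

For $0<\tau<1$, the numbers $k_\tau=\inf\{f\ge\tau\}$ and $l_\tau=\inf\{g\ge\tau\}$ therefore satisfy $k_\tau l_\tau\ge\tau/(1-\tau)$. So

$$|\{f<\tau\}|+|\{g<\tau\}|\ge k_\tau+l_\tau\ge2\sqrt{\tau/(1-\tau)}.\tag{2.5}$$

Integrating over $\tau\in(0,1)$ gives $\int_0^\infty(1-f)+\int_0^\infty(1-g)\ge\pi$, which is (2.4).

Now use $1/a\ge2(1+r^2)-(1+r^2)^2a$ to get

$$2m\ge\int_0^\infty\Big(\frac{1-a}{r^2}+1-r^2a\Big)dr-2\int_0^\infty a\,dr.$$

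Averaging (2.3) and (2.4) over $e$ shows that the right side is at least $\pi-\pi=0$.

If $m=0$, equality holds throughout (2.5) for almost every $e$ and $\tau$. Then $\{f<\tau\}=(0,\sqrt{\tau/(1-\tau)})$ up to a null set, so $f(k)=k^2/(1+k^2)$. By continuity, $\rho=(1+|\zeta|^2)^{-1}$. The converse is immediate. ∎

## 3. Two concentration points

Write $Q_\lambda(u)=\int(|\nabla u|^2-\lambda u^2)$, and $Q_\lambda(\cdot,\cdot)$ for its bilinear form. We treat two cases together.

- **Case D.** The set $\omega$ is a nodal domain of a Dirichlet eigenfunction of $\Omega$ with eigenvalue $\mu$. The function $\phi$ is the absolute value of this eigenfunction on $\omega$, extended by zero; it is Lipschitz on $\mathbb R^3$. Put $X=H_0^1(\omega)$, $\sigma=4\pi$ and $S_*=S$.
- **Case N.** Put $\omega=\Omega$, $\mu=0$, $\phi=1$, $X=H^1(\Omega)$, $\sigma=2\pi$ and $S_*=2^{-2/3}S$.

In Case D we normalize $\phi$ so that

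$$\max_{x,y}\phi(x)\phi(y)|x-y|=1.\tag{3.1}$$

In both cases $\phi\in X$ and $Q_\mu(\phi,\cdot)=0$ on $X$. Testing this with $\phi w^2$ gives

$$Q_\mu(\phi w)=\int\phi^2|\nabla w|^2\qquad\text{for }w\in W^{1,\infty}(\omega).\tag{3.2}$$

**Lemma 5.** *There are distinct points $x_1,x_2$, joined by a path $\Gamma$ in $\omega$ (Case D) or in $\partial\Omega$ (Case N), and functions $s_i\ge0$ on $\omega\setminus\{x_i\}$ with $s_1s_2=0$. Each $s_i$ is bounded and Lipschitz outside every neighbourhood of $x_i$, and has the following properties.*

*(a) As $z\to x_i$,*

$$s_i(z)=\frac{1+o(1)}{\phi(x_i)^2|z-x_i|},\qquad \nabla s_i(z)=-\frac{z-x_i}{\phi(x_i)^2|z-x_i|^3}+o(|z-x_i|^{-2}).$$

*(b) There is a bounded function $W_i\ge0$ such that, for every Borel function $\psi\ge0$,*

$$\int_{\{s_i>0\}}\psi(s_i)\phi^2|\nabla s_i|^2=\sigma\int_0^\infty\psi,\qquad \int_{\{s_i>0\}}\psi(s_i)\phi^6=\sigma\int_0^\infty\psi W_i.$$

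*(c) For some $c>0$ and all large $s$, we have $1+c/s\le s^4W_i(s)\le1+s^{-1/2}$.*

*Proof in Case D.* Let $x_1,x_2\in\omega$ attain (3.1). Consider the Möbius map

$$T(z)=\frac1{\phi(x_2)^2}\Big(\frac{z-x_2}{|z-x_2|^2}-\frac{x_1-x_2}{|x_1-x_2|^2}\Big).$$

It sends $x_1$ to $0$ and $x_2$ to $\infty$. Its conformal factor is $J(z)=(\phi(x_2)|z-x_2|)^{-2}$, and

$$|Tz-Tz'|^2=J(z)J(z')|z-z'|^2,\qquad |Tz|=\frac{\phi(x_1)|z-x_1|}{\phi(x_2)|z-x_2|}.\tag{3.3}$$

Define $\rho(Tz)=\phi(z)^2/J(z)$ and $\rho(T\infty)=0$. Then $\rho$ is continuous, and (2.1) follows from (3.1) and (3.3). Moreover,

$$\rho(Tz)=\big(\phi(z)\phi(x_2)|z-x_2|\big)^2,\qquad |Tz|^2\rho(Tz)=\big(\phi(z)\phi(x_1)|z-x_1|\big)^2.$$

So both $\rho(\zeta)$ and $|\zeta|^{-2}\rho(\zeta/|\zeta|^2)$ are smooth near $\zeta=0$, with value $1$ there.

Let $a(r)$ and $b(r)$ be the spherical means of $\rho$ and $\rho^3$. Linear terms average to zero, so

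$$a,\ b=1+O(r^2)\quad(r\to0),\qquad r^2a,\ r^6b=1+O(r^{-2})\quad(r\to\infty).\tag{3.4}$$

Also $a>0$, because $|Tz|$ takes every positive value on the connected set $\omega\setminus\{x_1,x_2\}$. Proposition 4 applies, and **$m>0$** because $\rho$ vanishes somewhere.

Define

$$s(r)=\frac1r-r+m-\int_0^r\Big(\frac1{t^2a(t)}-\frac1{t^2}-1\Big)dt.$$

Then $s'=-1/(r^2a)$, and

$$s=\frac1r+m+O(r)\quad(r\to0),\qquad s=-r-m+O(1/r)\quad(r\to\infty).\tag{3.5}$$

Put $s_1(z)=s(|Tz|)^+$ and $s_2(z)=s(|Tz|)^-$. Property (a) follows from (3.3)–(3.5) and the formula for $s'$.

Under $\zeta=Tz$, the measure $\phi^2|\nabla_zw|^2dz$ becomes $\rho|\nabla_\zeta w|^2d\zeta$, and $\phi^6dz$ becomes $\rho^3d\zeta$. Polar coordinates give (b) with $W_1(s)=W(s)$ and $W_2(s)=W(-s)$, where $W(s(r))=r^4a(r)b(r)$. By (3.4) and (3.5),

$$s^4W(s)=1+\frac{4m}{|s|}+O(s^{-2})\qquad(|s|\to\infty).$$

This proves (c).

*Proof in Case N.* At a point of $\overline\Omega$ farthest from the origin, the principal curvatures of $\partial\Omega$ are positive. Choose distinct points $x_1,x_2$ in a connected boundary patch where they remain positive. Let $h_i>0$ be one quarter of their sum at $x_i$.

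Writing $\partial\Omega$ as a graph over its tangent plane gives

$$\alpha_i(r):=\frac1{2\pi}\mathcal H^2(\Omega\cap\partial B_r(x_i))=r^2\big(1-h_ir+O(r^2)\big).$$

Fix a small $r_0<|x_1-x_2|/2$. With $r=|z-x_i|$, put $s_i=0$ for $r\ge r_0$, and

$$s_i=\int_r^{r_0}\frac{dt}{\alpha_i(t)}=\frac1r+h_i\log\frac1r+O(1)\qquad\text{for }r<r_0.$$

Then (a) holds. Polar coordinates give (b) with $W_i(s_i)=\alpha_i(r)^2$. Finally $s_i^4W_i(s_i)=1+4h_ir\log(1/r)+O(r)$, which gives (c). ∎

## 4. A path below the two-bubble level

For $u\in X\setminus\mathbb R\phi$, define

$$\mathcal R(u)=\frac{Q_\mu(u)}{\min_{t\in\mathbb R}\|u-t\phi\|_6^2}.$$

**Proposition 6.** *In both cases there is a continuous path in $X\setminus\mathbb R\phi$, from some function to its negative, on which $\max\mathcal R<2^{2/3}S_*$.*

*Proof.* **Step 1: the cost of the constraint.** By strict convexity, the polynomial $(\xi-1)^6-\xi^6+6\xi^5$ is positive. It tends to infinity with $|\xi|$, so it has a minimum $c_0>0$. By homogeneity, $(\xi-t)^6\ge\xi^6-6\xi^5t+c_0t^6$ for all real $\xi,t$. Integrating and minimizing in $t$, we get

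$$\min_t\|u-t\phi\|_6^6\ge\int u^6-C\Big|\int u^5\phi\Big|^{6/5}.\tag{4.1}$$

**Step 2: two peaks.** Let $F(t)=t/\sqrt{1+t^2}$, and set

$$E=\int_0^\infty F'^2=\frac{3\pi}{16},\qquad I=\int_0^\infty t^{-4}F^6=\frac\pi{16}.$$

Then $S_*=\sigma E/(\sigma I)^{1/3}$. For large $L$ put

$$w_i=L^{1/2}F(s_i/L),\qquad u_i=\phi w_i.$$

By (a), $w_i\in W^{1,\infty}(\omega)$, so $u_i\in X$. Also $u_1u_2=0$. From (3.2), (b) and (c), with $c_1>0$ independent of $L$,

$$Q_\mu(u_i)=\sigma E,\qquad \int u_i^6\ge\sigma I\Big(1+\frac{c_1}L\Big),\qquad \int u_i^5\phi=\frac{\sigma}{L^{1/2}}\int_0^\infty t^{-4}F^5+O(L^{-1}).\tag{4.2}$$

For the last two estimates, substitute $s=Lt$ and note that $\int t^{-5}F^6$ and $\int t^{-9/2}F^5$ are finite. Since $F(t)\le t$, the bounded range of $s$ not covered by (c) contributes only $O(L^{-3})$ and $O(L^{-5/2})$, respectively.

**Step 3: from $u_1$ to $-u_2$.** Let $u=u_1\cos\theta-u_2\sin\theta$ with $0\le\theta\le\pi/2$, and let $d=|\cos2\theta|$. Then $Q_\mu(u)=\sigma E$, and

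$$\cos^6\theta+\sin^6\theta=\tfrac14(1+3d^2),\qquad|\cos^5\theta-\sin^5\theta|\le5d.$$

By (4.1) and (4.2),

$$\min_t\|u-t\phi\|_6^6\ge\frac{\sigma I}4\Big(1+\frac{c_1}L+3d^2\Big)-Cd^{6/5}L^{-3/5}-CL^{-6/5}.$$

Young's inequality gives $Cd^{6/5}L^{-3/5}\le\frac34\sigma Id^2+C'L^{-3/2}$. For large $L$ the minimum therefore exceeds $\sigma I/4$, uniformly in $\theta$. Hence $\mathcal R(u)<2^{2/3}S_*$ on this arc.

**Step 4: from $-u_2$ to $-u_1$.** Let $U(\zeta)=(1+|\zeta|^2)^{-1/2}=F(1/|\zeta|)$, and put

$$V_{\varepsilon,\xi}(z)=\chi(z-\xi)\,\varepsilon^{-1/2}U\big((z-\xi)/\varepsilon\big).$$

Here $\chi$ is a cutoff equal to $1$ near $0$. Its support is small enough that $V_{\varepsilon,\xi}\in X$ for all $\xi\in\Gamma$. Rescaling shows that, as $\varepsilon\to0$ and uniformly in $\xi\in\Gamma$,

$$Q_\mu(V_{\varepsilon,\xi})\to\sigma E,\qquad\int_\omega V_{\varepsilon,\xi}^6\to\sigma I,\qquad\int_\omega V_{\varepsilon,\xi}^5\phi\to0.\tag{4.3}$$

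Set $\varepsilon_i=1/(L\phi(x_i)^2)$. We claim that $\|u_i-V_{\varepsilon_i,x_i}\|_{H^1(\omega)}\to0$ as $L\to\infty$.

Since $w_i\le L^{-1/2}s_i$ and $s_i\in L^2$, both $u_i$ and $w_i\nabla\phi$ tend to $0$ in $L^2$. Outside a fixed small ball about $x_i$, we have $\nabla w_i=O(L^{-1/2})$. Inside this ball, write $z=x_i+\varepsilon_i\zeta$. By (a), the field $\varepsilon_i^{3/2}(\phi\nabla w_i)(z)$ converges pointwise to $\nabla U(\zeta)$ and is bounded by $C|\nabla U(\zeta)|$. Dominated convergence proves the claim.

Now join $-u_2$ to $-V_{\varepsilon_2,x_2}$ by a segment. Move $\xi$ along $\Gamma$ to $x_1$, while moving $\varepsilon$ linearly to $\varepsilon_1$. Then join $-V_{\varepsilon_1,x_1}$ to $-u_1$ by a segment. The limits (4.3) hold uniformly on this path as $L\to\infty$. By (4.1), the path avoids $\mathbb R\phi$ for large $L$, and $\mathcal R\to S_*$ uniformly on it. Together with Step 3, this gives the required path from $u_1$ to $-u_1$. ∎

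## 5. Compactness

Let $H=H_0^1(\Omega)$ in Case D. In Case N let $H=H^1(\Omega)$ and $\lambda=0$. Put $\beta=S_*^{3/2}$.

A *PS sequence of energy $M$* is a bounded sequence $(u_n)$ in $H$ such that $\int u_n^6\to M$ and

$$\sup_{\|v\|\le1}\Big|Q_\lambda(u_n,v)-\int u_n^5v\Big|\to0.$$

After passing to a subsequence, it converges weakly to a solution $u$ with $\int u^6\le M$.

**Lemma 7.** *Let $M<2\beta$. The following hold along a subsequence.*

*(i) In Case D, either $u_n\to u$ in $H$, or $M=\int u^6+\beta$ and $u_n=u\pm B_n+o(1)$ in $L^6$, where $B_n\ge0$ and $B_n\to0$ a.e.*

*(ii) In both cases, if $u=0$ and $M>0$, then $M=\beta$ and $\min(\|u_n^+\|_6,\|u_n^-\|_6)\to0$.*

*Proof.* In Case D, Struwe's global compactness theorem [St, Theorem III.3.1], valid for every real $\lambda$, gives

$$u_n=u+\sum_{i=1}^kB_n^i+o(1)\ \text{ in }D^{1,2}(\mathbb R^3),\qquad M=\int u^6+\sum_{i=1}^k\int(B^i)^6.$$

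Each $B_n^i$ is a concentrating rescaled translate of a nonzero solution $B^i\in D^{1,2}(\mathbb R^3)$ of $-\Delta B=B^5$. Solutions of one sign are the standard bubbles, of energy $S^{3/2}$. Sign-changing solutions have energy at least $2S^{3/2}$, as one sees by testing with $B^\pm$. So $k\le1$, and a bubble, if present, has one sign. This proves (i) and (ii) in Case D.

In Case N, suppose that $u_n\rightharpoonup0$ and $M>0$. Testing with $\chi u_n$, for $\chi\in C^1(\overline\Omega)$, shows that $|\nabla u_n|^2dz$ and $u_n^6dz$ have the same weak-* limit $\nu$ on $\overline\Omega$.

Cherrier's inequality [Ch] states that $\|v\|_6^2\le(S_*^{-1}+\epsilon)\|\nabla v\|_2^2+C_\epsilon\|v\|_2^2$ on $H^1(\Omega)$, for every $\epsilon>0$. Applied to $\chi u_n$, it gives

$$S_*\Big(\int\chi^6d\nu\Big)^{1/3}\le\int\chi^2d\nu.$$

Thus every Borel set has $\nu$-measure $0$ or at least $\beta$. Since $M<2\beta$, we get $\nu=M\delta_{x_0}$. Moreover $x_0\in\partial\Omega$, because at an interior point Sobolev's inequality would give $M\ge S^{3/2}=2\beta$.

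Flatten the boundary near $x_0$ by a diffeomorphism whose differential at $x_0$ is orthogonal. Cut off $u_n$ and reflect it evenly, obtaining $\tilde u_n\in H_0^1(B)$ on a ball $B$. For even test functions of norm at most one, the resulting error in the equation is at most

$$C\big(\|\,|z-x_0|\nabla u_n\|_2+\|\,|z-x_0|u_n^5\|_{6/5}+\|u_n\|_2\big).$$

This tends to zero because $\nu=M\delta_{x_0}$. Odd test functions contribute nothing. So $(\tilde u_n)$ is a weakly null Dirichlet PS sequence on $B$, with $\lambda=0$ and energy $2M<2S^{3/2}$. Case D now gives (ii). ∎

## 6. Proof of Theorems 1 and 3

Let $\Sigma$ be the unit sphere of $H$ for any equivalent Hilbert norm. Put

$$R(v)=R_\lambda(v)=\frac{Q_\lambda(v)}{\|v\|_6^2},\qquad\mathcal N=\{v\in\Sigma:\|v^+\|_6=\|v^-\|_6\}.$$

Since $\|v\|_{H^1}^2\le(R(v)+C)\|v\|_6^2$, the norm $\|v\|_6$ is bounded away from zero on each sublevel set of $R$ in $\Sigma$. So $\nabla R$ is bounded there. The negative gradient flow $\eta_t$ of $R$ on $\Sigma$ therefore exists for all $t\ge0$, and it is odd.

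**Lemma 8.** *Suppose $v_n\in\Sigma$, $R(v_n)\to\kappa>0$ and $R(\eta_1v_n)\to\kappa$. Then $\kappa^{1/4}v_n/\|v_n\|_6$ is a PS sequence of energy $\kappa^{3/2}$.*

*Proof.* We have $\int_0^1\|\nabla R(\eta_tv_n)\|^2dt\to0$. So there are $t_n\in[0,1]$ such that $y_n=\eta_{t_n}v_n$ satisfies $\nabla R(y_n)\to0$, $R(y_n)\to\kappa$ and $\|y_n-v_n\|\to0$. The formula

$$R'(y)\psi=2\|y\|_6^{-2}\Big(Q_\lambda(y,\psi)-R(y)\|y\|_6^{-4}\int y^5\psi\Big)$$

gives the assertion for $y_n$. The PS property is stable under perturbations tending to zero in $H$. ∎

Let $\gamma$ denote the Krasnoselskii genus. We use three standard facts [St, §II.5]:

- The sphere $\mathbb S^{k-1}$ has genus $k$.
- Odd continuous maps into $\Sigma$ do not decrease genus.
- If $A$ is compact and symmetric and $g:A\to\mathbb R^l$ is odd and continuous, then $\gamma(g^{-1}(0))\ge\gamma(A)-l$.

Define the nonlinear eigenvalues

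$$\Lambda_k=\inf\Big\{\max_AR:\ A\subset\Sigma\text{ compact and symmetric},\ \gamma(A)\ge k\Big\}.$$

For Theorem 1, let $\mu=\lambda_j\le\lambda<\lambda_{j+1}$. Let $\phi^{(1)}=\phi,\phi^{(2)},\dots,\phi^{(j)}$ be the absolute values of the eigenfunction on its $j$ nodal domains, extended by zero. For Theorem 3, let $j=1$ and $\phi^{(1)}=1$. We claim that

$$0<\Lambda_{j+1}\le\Lambda_{j+2}<(2\beta)^{2/3}.\tag{6.1}$$

A set of genus at least $j+1$ meets the $L^2$-orthogonal complement of the first $j$ eigenfunctions (of the constants, in Case N). The form $Q_\lambda$ is coercive there, which gives the lower bound.

For the upper bound, the path of Proposition 6 and its negative form an odd loop $h:\mathbb S^1\to X\setminus\mathbb R\phi$. It satisfies $\kappa_0:=\max\mathcal R\circ h<(2\beta)^{2/3}$. Extend $h$ to $\mathbb R^2$ by positive homogeneity of degree one, and set

$$\Theta(\xi,t_1,\dots,t_j)=h(\xi)+\sum_{i=1}^jt_i\phi^{(i)}.$$

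This map is odd, continuous and nowhere zero on $\mathbb S^{j+1}$. The nodal domains are disjoint and $Q_\mu(\phi^{(i)})=0$, so

$$Q_\lambda(\Theta)\le Q_\mu(\Theta)=Q_\mu(h(\xi))\le\kappa_0\|h(\xi)+t_1\phi\|_6^2\le\kappa_0\|\Theta\|_6^2.$$

Normalizing $\Theta$ gives $\Lambda_{j+2}\le\kappa_0$, and (6.1) follows.

Suppose now that there is no nontrivial solution of energy less than $2\beta$. Then every PS sequence of energy less than $2\beta$ is weakly null.

Let $k\in\{j+1,j+2\}$, and choose sets $A_n$ of genus at least $k$ with $\max_{A_n}R\to\Lambda_k$. Since $\gamma(\eta_1A_n)\ge k$, some $v_n\in A_n$ satisfies $R(\eta_1v_n)\ge\Lambda_k$. Lemmas 8 and 7(ii) give $\Lambda_k^{3/2}=\beta$. Therefore

$$\Lambda_{j+1}=\Lambda_{j+2}=S_*.$$

Take the sets $A_n$ for $k=j+2$. The function $\|v^+\|_6-\|v^-\|_6$ is odd, so $\gamma(A_n\cap\mathcal N)\ge j+1$. We can thus choose $v_n\in A_n\cap\mathcal N$ with $R(\eta_1v_n)\ge\Lambda_{j+1}=S_*$. Lemma 8 gives a PS sequence of energy $\beta$ whose positive and negative parts have equal $L^6$ norms. This contradicts Lemma 7(ii).

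Hence a nontrivial solution $u$ of energy less than $2\beta$ exists. In Case N it changes sign because $\int u^5=0$. In Case D, testing with the first eigenfunction $\phi_1>0$ gives

$$(\lambda_1-\lambda)\int u\phi_1=\int u^5\phi_1,\tag{6.2}$$

so $u$ changes sign because $\lambda\ge\lambda_1$. ∎

## 7. Proof of Theorem 2

We are in Case D, so $\beta=S^{3/2}$. For $\lambda<\lambda_1$ put $M_\lambda=(\inf R_\lambda)^{3/2}$.

By (6.1) with $j=1$, there is a compact symmetric set $A$ of genus at least $3$ on which $R_{\lambda_1}<(2\beta)^{2/3}$. Hölder's inequality gives $R_\lambda\le R_{\lambda_1}+(\lambda_1-\lambda)|\Omega|^{2/3}$. We can therefore fix $M_0\in(\beta,2\beta)$ and $\delta\in(0,\lambda_1)$ such that, for $\lambda_1-\delta<\lambda<\lambda_1$,

$$\max_AR_\lambda\le M_0^{2/3},\qquad 0<M_\lambda\le M_0-\beta<\beta.$$

Since $\inf R_\lambda<S$, this infimum is attained [BN]. So (D) has a positive solution $u_\lambda$ of energy $M_\lambda$.

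**Step 1: for small $\delta$, the function $u_\lambda$ is the only positive solution of energy at most $M_0-\beta$.**

Take a sequence of such solutions with parameters tending to $\lambda_1$. A subsequence is a PS sequence for $\lambda_1$ of energy less than $\beta$. By Lemma 7(i) it converges in $H$ to a nonnegative solution, which is zero by (6.2).

So for small $\delta$, all these solutions lie near $(\lambda_1,0)$ in $\mathbb R\times H$. By the Crandall–Rabinowitz theorem on bifurcation from a simple eigenvalue [CR], the nontrivial solutions there lie on one smooth curve $(\lambda(\tau),\tau z(\tau))$, with $z(0)=\phi_1$. Positive solutions have $\tau>0$. By (6.2),

$$\lambda_1-\lambda(\tau)=\tau^4\,\frac{\int z(\tau)^5\phi_1}{\int z(\tau)\phi_1}.$$

The right side is strictly increasing for small $\tau>0$, which proves uniqueness. From now on, fix $\lambda\in(\lambda_1-\delta,\lambda_1)$.

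**Step 2: the only possible loss of compactness.** Let $(u_n)$ be a PS sequence of energy $M\le M_0$ with both $\|u_n^\pm\|_6$ bounded away from zero. Suppose its weak limit $u$ does not change sign. We claim that, along a subsequence,

$$M=M_\lambda+\beta,\qquad\Big\{\lim\int(u_n^+)^6,\ \lim\int(u_n^-)^6\Big\}=\{M_\lambda,\beta\}.\tag{7.1}$$

The convergence cannot be strong. By Lemma 7(i), after a change of sign, $u_n=u-B_n+o(1)$. Dominated convergence gives $u_n^+\to u^+$ in $L^6$. Thus $u$ is nonzero and nonnegative, hence positive, and its energy is $M-\beta\le M_0-\beta$. Step 1 gives $u=u_\lambda$, and (7.1) follows.

**Step 3: there is a sign-changing solution of energy at most $M_0$.** Suppose not. We use the standard device of flow-invariant neighbourhoods of the positive and negative cones.

Give $H$ the norm $Q_\lambda^{1/2}$, and normalize $A$ to lie in $\Sigma_0=\{v\in\Sigma:R(v)\le M_0^{2/3}\}$. The operator $G=(-\Delta-\lambda)^{-1}:L^{6/5}\to L^6$ is bounded and preserves positivity. The flow is

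$$\dot v=-2\|v\|_6^{-2}\,v+2\|v\|_6^{-8}\,G(v^5).$$

On $\Sigma_0$, the norm $\|v\|_6$ lies between two positive constants. The functional $n(v)=\|v^-\|_6$ is sublinear, and

$$n(G(v^5))\le\|G((v^-)^5)\|_6\le Cn(v)^5.$$

Along the flow, the upper right derivative of $n$ is therefore at most $-cn+Cn^5$, with $c>0$. So for small $\theta>0$, the open sets

$$P_\pm=\{v\in\Sigma_0:\|v^\mp\|_6<\theta\}$$

are disjoint and forward invariant.

Let $O_\pm$ be the set of points of $A$ whose trajectories enter $P_\pm$. These sets are relatively open and disjoint, and $O_-=-O_+$. The compact set $Z=A\setminus(O_+\cup O_-)$ is the zero set of the odd function

$$v\mapsto\operatorname{dist}(v,A\setminus O_+)-\operatorname{dist}(v,A\setminus O_-).$$

Hence $\gamma(Z)\ge2$.

For $v\in Z$, the value $R(\eta_kv)$ decreases to a positive limit as $k\to\infty$. Lemma 8 and Step 2 show that this limit is $\kappa=(M_\lambda+\beta)^{2/3}$. By Dini's theorem, the convergence is uniform on $Z$.

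Since $\gamma(\eta_kZ)\ge2$, there is $v_k\in\eta_kZ\cap\mathcal N$. Both $R(v_k)$ and $R(\eta_1v_k)$ tend to $\kappa$. Lemma 8 then gives a PS sequence of energy $M_\lambda+\beta\le M_0$ whose positive and negative parts have equal $L^6$ norms. This contradicts (7.1), because $M_\lambda<\beta$.

**Step 4: the least energy is attained.** Let $M\le M_0$ be the infimum of the energies of sign-changing solutions, and let $(u_n)$ be a minimizing sequence. It is a PS sequence, and testing with $u_n^\pm$ gives $\int(u_n^\pm)^6\ge M_\lambda$. If its weak limit changes sign, that limit attains $M$.

Otherwise $M=M_\lambda+\beta$ by Step 2. We use the following case of a theorem of Cheikh Ali and Premoselli [CP1, Theorem 1.1].

> Let $\Omega\subset\mathbb R^3$ be smooth, bounded and connected, let $\lambda<\lambda_1$, and suppose $\inf R_\lambda<S$. Then every sequence of sign-changing solutions of (D) with $\limsup\int u_n^6\le S^{3/2}+M_\lambda$ has a subsequence converging in $C^2(\overline\Omega)$.

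The bounds $\int(u_n^\pm)^6\ge M_\lambda$ then pass to the limit. So the limit changes sign, a contradiction. ∎
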